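# Globally hypoelliptic abelian actions: the Damjanović–Tanis–Wang conjecture and vanishing of entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Damjanović, Tanis and Wang conjectured that every globally hypoelliptic homogeneous $\mathbb R^k$-action on a finite-volume space is smoothly conjugate to a translation action on a nilmanifold of step at most $k$. We prove that the conjugacy to a nilmanifold always exists. The step bound holds for $k\le2$, but for each $k\ge3$ the step can be arbitrarily large. We also prove that every globally hypoelliptic $\mathbb R^k$-action on a closed manifold, homogeneous or not, has zero entropy.

## 1. Introduction

Let $\alpha$ be a smooth action of $\mathbb R^k$ on a connected manifold $M$, with generators $X_1,\dots,X_k$, and put
$$\Delta=X_1^2+\dots+X_k^2 .$$
Distributions are continuous functionals on $C_c^\infty(M)$, and $\Delta$ acts on them by duality. The action is *globally hypoelliptic* (GH) if a distribution $u$ is a smooth density whenever $\Delta u$ is.

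For a flow on a closed manifold, GH is equivalent to being *cohomology-free*: every smooth function is a smooth coboundary plus a constant [Fo]. Greenfield–Wallach and Katok conjectured that such flows are conjugate to linear flows on tori. Flaminio, Forni and Rodriguez Hertz [FFRH] proved this for homogeneous flows.

For $k\ge2$ there are GH actions on non-toral nilmanifolds [CR, D]. Damjanović [D, Conjecture 5.2] conjectured that a compact quotient $G/\Gamma$ with a homogeneous GH action is a nilmanifold or an infranilmanifold. This was later sharpened. Below, $G$ is a connected Lie group and $D$ is a closed subgroup.

**Conjecture** [DTW, Conjecture 2]. *A GH homogeneous $\mathbb R^k$-action on a finite-volume space $G/D$ is smoothly conjugate to a homogeneous action on an $r$-step nilmanifold with $r\le k$.*

**Previous results.**

- The case $k=1$ is in [FFRH].
- Damjanović, Tanis and Wang [DTW] treated $G=\mathrm{SL}(n,\mathbb R)$ and $k=2$ with a quasi-unipotent generator. They also obtained the conjugacy to a nilmanifold for solvable $G$ with an ergodic quasi-unipotent generator.
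- Sandfeldt [S] proved that a locally free GH action is conjugate to a translation action on a nilmanifold if $M$ is a nilmanifold, if $b_1(M)\ge\dim M-1$, or if $k\ge\dim M-1$. He asked whether this holds for all GH actions.

Our first two theorems settle the conjecture.

**Theorem A.** *Every GH homogeneous $\mathbb R^k$-action on a finite-volume space $G/D$ is smoothly conjugate to an action by translations on a compact nilmanifold.*

**Theorem B.**

1. *If $k\le2$, this nilmanifold has step at most $k$.*
2. *For every $k\ge3$ and every $r>k$, some compact nilmanifold of step exactly $r$ carries a locally free GH action of $\mathbb R^k$ by translations.*

The step is determined by the fundamental group, so no conjugacy can lower it. The third theorem does not assume homogeneity.

**Theorem C.** *Let $\alpha$ be a GH action of $\mathbb R^k$, $k\ge1$, on a closed connected manifold. Then*
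$$\log\sup_x\|D_x\alpha_a\|=o(|a|)\qquad(|a|\to\infty).$$
*In particular, all Lyapunov exponents vanish and every $\alpha_a$ has zero topological entropy.*

Thus cohomology-free flows have zero entropy, and by suspension so do cohomology-free diffeomorphisms. To my knowledge this is new even for $k=1$, where [FFRH] excluded uniformly partially hyperbolic systems. The preprint [dS] asserts it for diffeomorphisms of tori, but its proof uses $h_\mu(f)\le\int\log|\det Df|\,d\mu$, which fails for hyperbolic toral automorphisms. We do not settle Sandfeldt's general question, which contains the Greenfield–Wallach conjecture.

**Method.** The key idea of [FFRH] is a dichotomy. Hyperbolicity produces orbits that keep away from a given point. In its absence, the Levi decomposition and representation theory produce singular invariant distributions, unless the space is a nilmanifold.

We carry this dichotomy to higher rank. There the hyperbolic case may have no singular invariant distribution at all (Remark 2.4), so we construct non-invariant solutions of $\Delta u=0$. Theorem C is a non-uniform version of the keep-away argument. We show that, under GH, an orbit segment cannot keep away from a typical segment with nearly the same endpoints. This is incompatible with positive entropy.

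## 2. Proof of Theorem A

Let $M=G/D$, with invariant probability measure $\mu$. We use $\mu$ to regard functions as distributions. Let $\pi(g)f=f\circ g^{-1}$ on $L^2(M)$.

We may assume that $G$ acts faithfully, so $d\pi$ identifies $\mathfrak g$ with an algebra of real-analytic vector fields. An orthogonal change of generators does not change $\Delta$. After making one and discarding zero generators, we may assume that $X_1,\dots,X_k$ are independent. Let $\mathfrak a$ be their span and $A=\exp\mathfrak a$.

Let $W^{-s}$ be the Banach space of distributions bounded for the norm $\sum_P\|Pf\|_2$, where $P$ runs over the monomials of degree at most $s$ in a basis of $\mathfrak g$. Equivalently, these are the sums $\sum_PPf_P$ with $f_P\in L^2$. We use only the following consequence of GH.

> **(H)** Every $u\in\bigcup_sW^{-s}$ with $\Delta u=0$ is a continuous function.

By pulling back, (H) passes to equivariant quotients of $M$. Applied to indicator functions, it shows that $A$ is ergodic. Hence
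$$\text{every $A$-invariant $u\in W^{-s}$ is constant.}\tag{2.1}$$
Also, $A$ contains an ergodic one-parameter subgroup [PS].

We quote five results. An element $X$ is *quasi-unipotent* if all eigenvalues of $\operatorname{ad}X$ are imaginary.

- **(Q1)** A homogeneous flow on a connected finite-volume space is either smoothly conjugate to a linear flow on a torus, or has infinitely many independent invariant distributions of finite Sobolev order [FFRH, Theorem 1.1].
- **(Q2)** An ergodic quasi-unipotent flow on a finite-volume homogeneous space of a connected solvable group is smoothly conjugate to a nilflow on a compact nilmanifold (Auslander, Starkov; see [FFRH, §4.2]).
- **(Q3)** If $R$ is the radical of $G$ and $D^0$ is solvable, then the closure of the image of $D$ in $G/R$ has solvable identity component (Auslander; [Rag, Theorem 8.24]).
- **(Q4)** Let $\Gamma$ be a lattice in a connected Lie group $S$, and $U$ a connected unipotent subgroup. Orbit closures of $U$ in $S/\Gamma$ are connected submanifolds [Rat], and minimal closed $U$-invariant sets are compact [Mar].
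- **(Q5)** Let $S$ be connected semisimple with finite center, and $P$ a minimal parabolic subgroup. The smooth vectors of an irreducible unitary representation of $S$ embed continuously and equivariantly in a smooth induced representation $\operatorname{Ind}_P^S\sigma$. Here $\sigma$ is finite-dimensional and trivial on the unipotent radical of $P$ (Casselman, Wallach; [W, 3.8.3 and 11.6.7]).

By (Q1) and (2.1), Theorem A holds for $k\le1$, with $M$ a torus. Assume from now on that $k\ge2$.

### The hyperbolic case

**Lemma 2.1.** *Under (H), every element of $\mathfrak a$ is quasi-unipotent.*

*Proof.* Suppose not. Choose a weight $\chi$ of $\mathfrak a$ on $\mathfrak g_{\mathbb C}$ with $|\operatorname{Re}\chi|>0$ maximal, and a joint eigenvector $Y=Y_1+iY_2$ for $\chi$. Since $2\operatorname{Re}\chi$ is not a weight, $[Y,\bar Y]=0$. So $Y_1$ and $Y_2$ commute.

The spectral theorem for the group they generate defines a self-adjoint operator $Q=-Y_1^2-Y_2^2\ge0$, and
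$$\pi(\exp X)\,Q\,\pi(\exp X)^{-1}=e^{2\operatorname{Re}\chi(X)}Q\qquad(X\in\mathfrak a).$$
Rotate the generators so that $c=2\operatorname{Re}\chi(X_1)>0$ and $\operatorname{Re}\chi$ vanishes on $\mathfrak a'=\langle X_2,\dots,X_k\rangle$.

On $\mathcal H_1=(\ker Q)^\perp$, the operator $c^{-1}\log Q$ and the group $\pi(\exp sX_1)$ satisfy the Weyl relations. The Stone–von Neumann theorem gives $\mathcal H_1=L^2(\mathbb R;\mathcal K)$ for some Hilbert space $\mathcal K$, with
$$Qf(t)=e^{ct}f(t),\qquad \pi(\exp sX_1)f(t)=f(t+s).$$
The group $\exp\mathfrak a'$ commutes with both, so it acts through a unitary representation $\pi_0$ of $\mathfrak a'$ on $\mathcal K$. Put
$$B=\Big(-\sum_{j\ge2}d\pi_0(X_j)^2\Big)^{1/2}.$$

If $B=0$, then $X_2Qf=0$ for all $f\in C_c^\infty(M)$. But by analyticity $X_2$ and $Y$ are both nonzero at some point, and there the principal symbol of $X_2Q$ is nonzero. Hence $B\neq0$.

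Choose $0\ne\xi\in\mathcal K$ with $B$-spectrum in an interval $[b,b']$, $b>0$, and an integer $m>b'/c$. Then $v(t)=(1+e^{ct})^{-m}e^{tB}\xi$ is a nonzero element of $\mathcal H_1$. Writing $f_1$ for the projection of $f$ to $\mathcal H_1$, define $u\in W^{-2m}$ by
$$u(f)=\langle(1+Q)^mf,v\rangle=\int\langle f_1(t),e^{tB}\xi\rangle\,dt .$$

We check that $u\ne0$. Let $E$ be the joint spectral measure of $Y_1,Y_2$. If $u$ vanishes on all translates of $f$, then the finite measure $(1+|\eta|^2)^m\,d\langle E(\eta)f,v\rangle$ has zero Fourier transform, so $\langle f,v\rangle=0$. This cannot hold for all $f\in C_c^\infty(M)$.

For $X'\in\mathfrak a'$ we have
$$u\big(\pi(\exp(sX_1+X'))f\big)=\int\langle f_1(t),\pi_0(-X')e^{(t-s)B}\xi\rangle\,dt .$$
On the spectral subspace for $[b,b']$, the operators $B$ and $d\pi_0(X_j)$ are bounded, and $B^2+\sum_{j\ge2}d\pi_0(X_j)^2=0$. Differentiating therefore gives $\Delta u=0$. The same formula shows that $u\circ\pi(\exp sX_1)$ has norm $O(e^{-bs})$ in $W^{-2m}$ as $s\to+\infty$.

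By (H) and the closed graph theorem, $\ker\Delta\cap W^{-2m}$ embeds continuously in $C(M)$, with the topology of locally uniform convergence. So $u$ is a continuous function with $u(\exp(sX_1)x)\to0$ for every $x$. Poincaré recurrence gives $u=0$, a contradiction. ∎

### The Levi reduction

The next lemma is essentially known (compare [FFRH, §3]). We prove it because $D$ need not be discrete.

**Lemma 2.2.** *If $A$ is ergodic and $G$ is not solvable, then $M$ has an equivariant quotient $S/\Gamma$, where $S$ is a nontrivial center-free semisimple quotient of $G$ and $\Gamma$ is a lattice.*

*Proof.* On any finite-volume homogeneous space, an ad-nilpotent element $Y$ normalizes the isotropy algebra $\mathfrak d$. Indeed, almost every $\operatorname{Ad}(g)\mathfrak d$ is recurrent under $\exp tY$ in the Grassmannian. Recurrent points of a unipotent flow on a Grassmannian are fixed, and the claim follows by continuity.

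*Step 1: $RD$ is not dense, where $R$ is the radical.* Suppose it is dense. Then $\mathfrak g_1=\mathfrak r+\mathfrak d$, being normalized by $RD$, is an ideal with radical $\mathfrak r$. A Levi subalgebra of $\mathfrak d$ is then a Levi subalgebra of $\mathfrak g_1$.

By Malcev's theorem, all Levi subalgebras of $\mathfrak g_1$ are conjugate under $\exp[\mathfrak g,\mathfrak r]$. Elements of $[\mathfrak g,\mathfrak r]$ are ad-nilpotent, so all these subalgebras lie in $\mathfrak d$. Their span is an ideal of $\mathfrak g$, and it is zero by faithfulness. Thus $D^0$ is solvable. By (Q3), $G/R$ is solvable, a contradiction.

*Step 2: if $E\supset RD$ is a closed subgroup, then $E^0$ is normal.* Let $F$ be the normalizer of $E^0$. Apply the opening remark to $(G/R)/(E/R)$. It shows that $F/R$ contains every noncompact simple factor of $G/R$. So $G$ acts on $G/F$ through a compact semisimple group, and $\pi_1(G/F)$ is finite. The closure of the image of $A$ is a torus that acts ergodically, hence transitively. Thus $G/F$ is a torus with finite fundamental group, that is, a point.

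*Step 3.* Choose a proper closed subgroup $E\supset RD$ of maximal dimension. Then $\Gamma_1=E/E^0$ is a lattice in the nontrivial semisimple group $G_1=G/E^0$. Let $Z$ be the center of $G_1$.

The closure of $\Gamma_1Z$ normalizes $\Gamma_1$. If this closure were $G_1$, then $\Gamma_1$ would be central and $G_1=Z$, which is absurd. By maximality the closure is discrete. Take $S=G_1/Z$ and $\Gamma=\Gamma_1Z/Z$. ∎

### The semisimple case

**Lemma 2.3.** *For such $S/\Gamma$, no abelian subalgebra $\mathfrak a\subset\mathfrak s$ of quasi-unipotent elements satisfies (H).*

*Proof.* Assume (H). The Jordan decomposition gives $A\subset TU$, where $T$ is a compact torus, $U$ is connected and unipotent, and $T$ commutes with $U$. If $S$ were compact, then $U$ would be trivial and $A\subset T$ would not be ergodic. So $S$ is noncompact.

By (Q4), a $U$-orbit closure $Y$ of least dimension is minimal, hence compact. The compact set $TY$ carries an $A$-invariant probability measure. Having compact support, this measure lies in some $W^{-s}$, so it equals $\mu$ by (2.1). Hence $S/\Gamma$ is compact, and $L^2(S/\Gamma)$ is a direct sum of irreducible representations.

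Choose a maximal compact subgroup $K\supset T$ and a minimal parabolic $P$ whose unipotent radical contains $U$. Then $S=PK$. Since $\dim K<\dim S$, there are nonconstant $K$-invariant functions. So some irreducible summand $V$ orthogonal to the constants contains a $K$-fixed vector $v\ne0$, which is necessarily smooth.

Let $w\mapsto F_w$ be the embedding in (Q5), where $F_w(pg)=\sigma(p)F_w(g)$ and $S$ acts by right translation. The function $F_v$ is nonzero and right $K$-invariant, so $F_v(1)\ne0$. A suitable coordinate of $F_w(1)$ is therefore a continuous $U$-invariant functional $\ell$ on $V^\infty$ with $\ell(v)\neq0$.

Let $p_V$ be the orthogonal projection onto $V$, and set
$$u(f)=\int_T\ell(\pi(t)p_Vf)\,dt .$$
This distribution is $TU$-invariant, with $u(1)=0$ and $u(v)\ne0$. This contradicts (2.1). ∎

**End of the proof of Theorem A.** By the three lemmas, $G$ is solvable and $\mathfrak a$ consists of quasi-unipotent elements. This case is [DTW, Theorem 2]; here is a short argument.

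By (Q2), an ergodic one-parameter subgroup of $A$ is smoothly conjugate to a nilflow $\exp tX$ on a compact nilmanifold $N/\Gamma$. In the frame of right-invariant vector fields, $X_j$ becomes a smooth map $v_j:N/\Gamma\to\mathfrak n$. Commutation means
$$v_j(\exp(tX)x)=e^{t\operatorname{ad}X}v_j(x).$$
This is a bounded polynomial in $t$, hence constant in $t$. By ergodicity $v_j$ is constant. So $A$ acts by translations. ∎

**Remark 2.4.** Invariant distributions alone cannot prove Theorem A. Let $\lambda^{\pm1}$ and $e^{\pm i\vartheta}$ be the roots of the Salem polynomial $x^4-x^3-x^2-x+1$. Embed $\mathbb Z[\lambda]$ as a lattice in $V=\mathbb R^2\times\mathbb C$. Let $(t,\varphi)\in\mathbb R^2$ act on $V$ by $\operatorname{diag}(e^t,e^{-t},e^{i\varphi})$, and put
$$G=\mathbb R^2\ltimes V,\qquad \Gamma=\langle(\log\lambda,\vartheta),(0,2\pi)\rangle\ltimes\mathbb Z[\lambda].$$
The $t$-axis and $\mathbb C$ generate an abelian subgroup. The orbits of $\mathbb C$ are dense linear leaves in the fibres of $G/\Gamma\to\mathbb T^2$, and the $t$-axis induces an irrational linear flow on the base. By Fourier series, every invariant distribution is constant. Yet $\Gamma$ has exponential growth, so $G/\Gamma$ is not a nilmanifold.

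## 3. Proof of Theorem B

### 3.1. Rank at most two

The case $k\le1$ was noted above. Suppose $k=2$ and $M=N/\Gamma$ has step at least $3$, with $N$ simply connected. Write $\mathfrak n=\mathfrak n_1\supset\mathfrak n_2\supset\cdots$ for the lower central series. Passing to a quotient nilmanifold, we may assume $\mathfrak n_3\ne0=\mathfrak n_4$.

The further quotient by the center $\mathfrak z$ is not a torus. By the rank one case, the image of $\mathfrak a$ there is two-dimensional. So $\dim\mathfrak a=2$ and $\mathfrak a\cap\mathfrak z=0$. In particular, $\mathfrak a\cap\mathfrak n_3=0$.

Choose a basis $X,X'$ of $\mathfrak a$ with $\exp tX$ ergodic. Then $X$ lies in no proper rational ideal. Both the centralizer of $\mathfrak n_2$ and $\{Z:[Z,\mathfrak n]\subset\mathfrak n_3\}$ are proper rational ideals. Hence there are $W\in\mathfrak n_2$ and $Y\in\mathfrak n$ with
$$0\ne[X,W]\in\mathfrak n_3,\qquad [X,Y]\notin\mathfrak n_3 .$$

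**Claim.** *For some $\lambda_0\in\mathfrak a^\perp$, the functionals $\lambda_0\circ\operatorname{ad}X$ and $\lambda_0\circ\operatorname{ad}X'$ are independent.*

Let $S,S':\mathfrak n\to\mathfrak n/\mathfrak a$ be induced by $\operatorname{ad}X$ and $\operatorname{ad}X'$. Note that $SW\ne0$. If the claim fails, then in the symmetric algebra of $\mathfrak n/\mathfrak a$,
$$SW\cdot S'Z=S'W\cdot SZ\qquad\text{for all }Z\in\mathfrak n.\tag{3.1}$$

If $\mathfrak a\cap\mathfrak n_2\ne0$, take $X'$ in this intersection. Then $S'W=0$, so $S'=0$ by (3.1). Hence $[X',\mathfrak n]\subset\mathfrak a\cap\mathfrak n_3=0$.

If $\mathfrak a\cap\mathfrak n_2=0$, then $SW$ and $SY$ are independent. Unique factorization in (3.1) with $Z=Y$ gives $S'W=cSW$ for some $c$, and then $S'=cS$. Hence $[X'-cX,\mathfrak n]\subset\mathfrak a\cap\mathfrak n_2=0$.

Both cases contradict $\mathfrak a\cap\mathfrak z=0$, which proves the claim.

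By the claim, the map $N\times\mathfrak a^\perp\to\mathfrak n^*$, $(g,\lambda)\mapsto\operatorname{Ad}^*(g)\lambda$, is a submersion at $(1,\lambda_0)$. Its image is a cone with nonempty interior, so it contains a nonzero rational functional and all its multiples.

A rational functional has a rational polarization. For a suitable integer multiple, the associated character is trivial on the lattice of the polarizing subgroup, so its Kirillov representation occurs in $L^2(N/\Gamma)$ [Ri]. Thus $L^2(N/\Gamma)$ contains a nontrivial irreducible representation $\operatorname{Ind}_P^N\chi_\lambda$ with $\lambda\in\mathfrak a^\perp$.

Its smooth vectors are the Schwartz sections over $N/P$ [CG, §4.1]. The character $\chi_\lambda$ is trivial on $A\cap P$, and $A/(A\cap P)\to N/P$ is a closed algebraic embedding. Hence
$$F\mapsto\int_{A/(A\cap P)}F(a)\,da$$
is a nonzero continuous $A$-invariant functional. Composed with the orthogonal projection, it gives a nonzero invariant distribution vanishing on constants. This contradicts (2.1). ∎

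### 3.2. Rank at least three

**The action.** Put $m=r-1\ge k$. Let $V$ be the space of real polynomials of degree at most $m$ in $x=(x_1,x_2)$, and let $V_{\mathbb Z}$ consist of those with integer coefficients. Set
$$N=\mathbb R^2\ltimes V,\qquad x^{-1}wx=w(\cdot+x),\qquad\Gamma=\mathbb Z^2\ltimes V_{\mathbb Z}.$$
Then $M=N/\Gamma$ is a compact nilmanifold of step $m+1=r$.

Let $\beta=2^{1/(m+1)}$ and $y=x_2-\beta x_1$. Choose distinct real numbers $\gamma_2,\dots,\gamma_k$, where $\gamma_2=0$ and $\gamma_3=\gamma$ is an algebraic integer of degree greater than $m^2(m+1)$. Define
$$X_1=\omega=(1,\beta)\in\mathbb R^2,\qquad X_j=(y+\gamma_j)^m\in V\quad(2\le j\le k).$$
These elements are independent, and they commute because $\partial_\omega y=0$. So they generate a locally free action.

It suffices to solve $\Delta u=f$ smoothly for every smooth $f$ of mean zero. Indeed, by duality every distribution in $\ker\Delta$ is then constant. So any distributional solution of $\Delta u=f$ differs from a smooth one by a constant.

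**Fourier expansion.** Write elements of $N$ as $xv$. For $\lambda\in V^*$ put $\lambda_x(w)=\lambda(w(\cdot+x))$. Functions on $M$ have expansions
$$f=\sum_{\lambda\in V_{\mathbb Z}^*}f_\lambda(x)e^{2\pi i\lambda(v)},\qquad f_\lambda(x+z)=f_{\lambda_z}(x)\quad(z\in\mathbb Z^2).\tag{3.2}$$
Up to sign, $w\in V$ acts on $f_\lambda$ as multiplication by $2\pi i\lambda_x(w)$, and $\mathbb R^2$ acts by differentiation. All derivatives of a smooth $f$ along $\mathfrak n$ are bounded. Hence, for every multi-index $\nu$ and every $n$,
$$|\partial^\nu f_\lambda(x)|\le C_{\nu,n}\|\lambda_x\|^{-n}\qquad(x\in\mathbb R^2,\ \lambda\ne0).\tag{3.3}$$
The operator $\Delta$ acts on $f_\lambda$ as $\partial_\omega^2-\kappa_\lambda^2$, where
$$\kappa_\lambda(x)=2\pi\Big(\sum_{j\ge2}p_\lambda(y(x)+\gamma_j)^2\Big)^{1/2},\qquad p_\lambda(s)=\sum_{i=0}^m\binom mi\lambda(y^i)s^{m-i}.$$
The function $\kappa_\lambda$ is constant in the direction $\omega$, and $\kappa_\lambda(x+z)=\kappa_{\lambda_z}(x)$ for $z\in\mathbb Z^2$.

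**A Diophantine bound.** There are $c,C>0$ such that
$$\|\lambda_x\|\ge c,\qquad\kappa_\lambda(x)\ge c\|\lambda_x\|^{-C}\qquad(x\in\mathbb R^2,\ 0\ne\lambda\in V^*_{\mathbb Z}).\tag{3.4}$$
By equivariance it suffices to prove this for $x\in[0,1]^2$. There $\|\lambda_x\|\asymp\|\lambda\|$, which gives the first inequality.

The numbers $1,\beta,\dots,\beta^m$ are independent over $\mathbb Q$. So $\lambda(y^i)=0$ forces $\lambda$ to vanish on all monomials of degree $i$, and therefore $p_\lambda\ne0$. Its coefficients lie in $\mathbb Z[\beta]$, and all their conjugates are $O(\|\lambda\|)$. If $p_\lambda$ is constant, (3.4) follows because its field norm is a nonzero integer.

Otherwise, let $\varrho$ be the resultant of $p_\lambda(s)$ and $p_\lambda(s+\gamma)$. A difference of two roots of $p_\lambda$ has degree at most $m^2(m+1)$ over $\mathbb Q$, so it is not $\gamma$. Thus $\varrho$ is a nonzero element of $\mathbb Z[\beta,\gamma]$, with all conjugates $O(\|\lambda\|^{2m})$. Taking the norm gives $|\varrho|\ge c\|\lambda\|^{-C}$. Finally,
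$$\varrho=g_1(s)p_\lambda(s)+g_2(s)p_\lambda(s+\gamma),$$
where $g_1,g_2$ have degree less than $m$ and coefficients $O(\|\lambda\|^{2m})$. Evaluating at $s=y(x)$ gives (3.4).

**The solution.** For $\lambda=0$, solve $\partial_\omega^2u_0=f_0$ on $\mathbb T^2$. This is possible because $\beta$ is Diophantine. For $\lambda\ne0$, put
$$u_\lambda(x)=-\int_{\mathbb R}\frac{e^{-\kappa_\lambda(x)|t|}}{2\kappa_\lambda(x)}\,f_\lambda(x+t\omega)\,dt .$$
These functions satisfy $(\partial_\omega^2-\kappa_\lambda^2)u_\lambda=f_\lambda$ and the equivariance in (3.2).

It remains to show rapid decay in $\lambda$, with all derivatives, for $x$ in a bounded set. Put $b=1+\|\lambda_{x+t\omega}\|$. Then
$$\|\lambda\|\le C(1+|t|)^mb,\qquad \kappa_\lambda(x)=\kappa_\lambda(x+t\omega)\ge cb^{-C}.$$
So each $x$-derivative of the kernel is at most $e^{-\kappa_\lambda(x)|t|}$ times a polynomial in $b$ and $|t|$. Moreover,
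$$e^{-\kappa_\lambda(x)|t|}\le C_n\,b^{Cn}(1+|t|)^{-n}\qquad\text{for every }n.$$
By (3.3), each $x$-derivative of the integrand is therefore $O(b^{-n}(1+|t|)^{-n})$ for every $n$. Hence it is $O(\|\lambda\|^{-n}(1+|t|)^{-2})$ for every $n$. The Fourier series of $u$ converges in $C^\infty(M)$, and $\Delta u=f$. ∎

## 4. Proof of Theorem C

Now $M$ is a closed connected Riemannian manifold of dimension $d$, and $\alpha$ is GH. Fix $\Lambda\ge1$ with
$$\operatorname{Lip}(\alpha_a)\le e^{\Lambda|a|},\qquad\operatorname{dist}(\alpha_ax,x)\le\Lambda|a|.$$
The first lemma is known [DTW, S].

**Lemma 4.1.** *The action is minimal and uniquely ergodic, and its invariant probability $\mu$ is a positive smooth density. There are $s,C$ such that every $\phi\in C^\infty(M)$ can be written $\phi=\int\phi\,d\mu+\Delta u$, with $u$ smooth and $\|u\|_{C^1}\le C\|\phi\|_{C^s}$.*

*Proof.* By GH, invariant measures are smooth. A minimal set carries one, so it has interior, is open, and equals $M$. By minimality, invariant densities vanish nowhere and have constant ratios.

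With respect to $\mu$, the operator $\Delta$ is symmetric. Its distributional kernel consists of the constants, by GH and integration by parts. The closed graph theorem gives, for each $j\ge1$, an $s$ with
$$\|u\|_{C^j}\le C(\|\Delta u\|_{C^s}+\|u\|_2).$$
For $u$ of mean zero, the Arzelà–Ascoli theorem allows us to drop the last term. So $\Delta$ has closed range in $C^\infty(M)$. By Hahn–Banach, the range consists of all functions of mean zero. ∎

By minimality and commutativity, all points have the same stabilizer. Restricting to the orthogonal complement of its identity component, we may assume that the action is locally free.

By commutativity and ergodicity, the Lyapunov exponents of $\alpha_a$ are $\mu$-almost everywhere constant. Their sum is zero. The largest one,
$$\lambda(a)=\lim_{t\to+\infty}\frac1t\int\log\|D\alpha_{ta}\|\,d\mu,$$
is subadditive and positively homogeneous in $a$. Hence $K=\{\lambda=0\}$ is a linear subspace, and every $a\notin K$ has exponents of both signs.

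**Suppose that $K\ne\mathbb R^k$.** Fix a unit vector $e\perp K$ and write $t(a)=\langle a,e\rangle$.

### Close returns lie in a thin cone

We use the following part of Pesin theory [BP]. For $v\notin K$ there is $\kappa>0$ such that almost every stable manifold of $\alpha_v$ is a countable union of compact embedded $C^1$ discs $W$, of positive dimension, with
$$\operatorname{Lip}(\alpha_{tv}|_W)\le C_We^{-\kappa t}\qquad(t\ge0).$$
By absolute continuity, a Borel set meeting all these discs in sets of zero leaf volume is $\mu$-null.

**Lemma 4.2.** *Let $\theta>0$. For almost every $x$ there is $L$ such that*
$$\operatorname{dist}(\alpha_ax,x)\ge|a|^{-k-1}\quad\text{whenever }|a|\ge L\text{ and }|t(a)|\ge\theta|a|.$$

*Proof.* By compactness, it suffices to treat, for each unit vector $v\notin K$, the cone
$$\mathcal C=\{a:\ \big|a-|a|v\big|<\kappa|a|/(2\Lambda)\}.$$
Fix a disc $W$ as above. For $a\in\mathcal C$ we have $\operatorname{diam}\alpha_aW\le Ce^{-\kappa|a|/2}$.

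Vectors tangent to orbits are not contracted. So $(b,y)\mapsto\alpha_by$ is an immersion along $\{0\}\times W$. Hence there are $\varepsilon,c>0$ with
$$\operatorname{dist}(\alpha_by,y')\ge c\operatorname{dist}(y,y')\qquad(|b|\le\varepsilon,\ y,y'\in W).$$

Tile $\mathbb R^k$ by congruent cubes $Q$ of diameter $\varepsilon$. Let $E_Q$ be the set of $y\in W$ with $\operatorname{dist}(\alpha_ay,y)<|a|^{-k-1}$ for some $a\in Q\cap\mathcal C$. If $y,y'\in E_Q$ correspond to $a,a'$, then
$$c\operatorname{dist}(y,y')\le\operatorname{dist}(\alpha_{a'-a}y,\alpha_{a'}y)+\operatorname{dist}(\alpha_{a'}y,\alpha_{a'}y')+\operatorname{dist}(\alpha_{a'}y',y').$$
For distant cubes, the right side is $O(\operatorname{dist}(0,Q)^{-k-1})$. So the leaf volumes of the sets $E_Q$ are summable. The Borel–Cantelli lemma and absolute continuity finish the proof. ∎

### A lemma on subharmonic functions

Write $\nabla^2$ for the Euclidean Laplacian on $\mathbb R^k$. The next proof combines propagation of smallness with a growth argument in the style of Landis.

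**Lemma 4.3.** *For every $p\ge1$ there is $\theta>0$ with the following property. For every $L$ and all sufficiently large $n$, no real $C^2$ function $w$ on $B(0,4n)$ satisfies all of:*

1. *$|w|\le n^p$ and $\nabla^2w\ge0$;*
2. *$\nabla^2w(a)=0$ when $|a|\ge L$ and $|t(a)|\ge\theta|a|$;*
3. *$|w|\le\exp(-\sqrt n)$ on $B(t_+e,1)\cup B(-t_-e,1)$, for some $t_\pm\in[n,2n]$;*
4. *$\int_{B(0,1)}\nabla^2w\ge n^{-p}$.*

*Proof.* Suppose $w$ exists, and put $v=n^{-p}w$, so that $|v|\le1$. For $0<\delta\le1/4$ define
$$\Omega^\pm_\delta(\rho)=\{\rho/4<|a|<4\rho,\ \pm t(a)>\delta|a|\},$$
$$F^\pm_\delta(\rho)=\{\rho/3\le|a|\le3\rho,\ \pm t(a)\ge2\delta|a|\}.$$
Each $\Omega^\pm_\delta(\rho)$ is connected. Suppose $v$ is harmonic on it and $B\subset F^\pm_\delta(\rho)$ is a ball of radius $\rho/16$. The three-balls inequality along a chain of balls gives
$$\sup_{F_\delta^\pm(\rho)}|v|\le C_\delta\big(\sup_B|v|\big)^{\sigma_\delta},\qquad0<\sigma_\delta<1.\tag{4.1}$$
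By scaling, the constants depend only on $k$ and $\delta$.

Put $\sigma=\sigma_{1/4}$ and fix $\beta\in(0,1/2)$ with $\sigma^\beta\ge2^{-1/6}$. Thus $\beta$ depends only on $k$. Let $\rho_j=2^{-j}n$ and $J=\lfloor\beta\log_2n\rfloor$. Then $\rho_J/4\ge L$ for large $n$. We choose $\theta\le1/4$ in Step 2.

*Step 1: $v$ is very small outside the thin cone.* The function $v$ is harmonic on $B(\pm t_\pm e,n/4)$. Its mean square over the concentric ball of radius $\rho$ has the form $\sum c_i\rho^{2i}$ with $c_i\ge0$. It is therefore log-convex in $\log\rho$.

Using the radii $1$, $n/8$, $n/4$ and condition 3, the mean square at radius $n/8$ is at most $\exp(-c\sqrt n/\log n)$. So $|v|\le\exp(-n^{1/3})$ on $B(\pm t_\pm e,n/16)$.

Apply (4.1) with $\delta=1/4$ at the scales $\rho_0,\dots,\rho_J$ in turn. At scale $\rho_{j+1}$ use the ball $B(\pm\rho_{j+1}e,\rho_{j+1}/16)$, which lies in $F^\pm_{1/4}(\rho_j)$. We obtain
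$$\sup_{F^\pm_{1/4}(\rho_j)}|v|\le C\exp(-\sigma^{j+1}n^{1/3})\le C\exp(-\sigma n^{1/6})\qquad(0\le j\le J).$$
One more application at each scale, now with $\delta=\theta$, gives for large $n$
$$|v|\le\tau:=\exp(-n^{1/7})\quad\text{on }F^\pm_\theta(\rho_j),\qquad0\le j\le J.$$

*Step 2: an upper bound near the origin.* Let $M_j$ be the maximum of $\max(v,0)$ on $\{|a|\le\rho_j\}$, for $j\ge-1$.

Suppose $|a|=\rho_j$. The part of $B(a,\rho_j/2)$ outside $F^+_\theta(\rho_j)\cup F^-_\theta(\rho_j)$ lies in the slab $|t|\le3\theta\rho_j$. It has relative volume at most $C_k\theta$, where $C_k$ depends only on $k$. The sub-mean value inequality and the maximum principle give
$$M_j\le C_k\theta\,M_{j-1}+\tau\qquad(0\le j\le J).$$
Choose $\theta$ so that $(C_k\theta)^\beta\le2^{-2p-k-1}$. Iterating gives $M_{J-2}=O(n^{-2p-k-1})$.

*Step 3: Green's formula.* Let $z=\rho_Je$, so $|v(z)|\le\tau$. The ball $B(z,3\rho_J)$ lies in $B(0,\rho_{J-2})$. Its Green function $g$ with pole $z$ is nonnegative, and $g\ge c\rho_J^{2-k}\ge cn^{-k}$ on $B(0,1)$.

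The integral $\int g\,\nabla^2v$ equals the mean of $v$ over the boundary sphere minus $v(z)$. By conditions 1 and 4,
$$cn^{-2p-k}\le\int g\,\nabla^2v\le M_{J-2}+\tau=O(n^{-2p-k-1}).$$
This is false for large $n$. ∎

### Orbits with close endpoints cannot keep away

**Lemma 4.4.** *Let $q\ge k+2$ and $\eta>0$. There is a set $Z$ with $\mu(Z)>1-\eta$ such that the following holds for all large $n$. Suppose $z\in Z$, $y\in M$, $t_\pm\in[n,2n]$, and*
$$\operatorname{dist}(\alpha_az,\alpha_ay)\le\exp(-2\sqrt n)\quad\text{for }a=t_+e\text{ and }a=-t_-e.$$
*Then $\operatorname{dist}(\alpha_ay,z)<n^{-q}$ for some $|a|\le4n$.*

*Proof.* Put $p=q(s+k)+1$ and take $\theta$ from Lemma 4.3. Choose $L$ so that the conclusion of Lemma 4.2 holds on a set $Z$ with $\mu(Z)>1-\eta$. Suppose the assertion fails for some $z$ and $y$.

Choose $\phi\ge0$ supported in $B(z,n^{-q})$, equal to $1$ on $B(z,n^{-q}/2)$, with $\|\phi\|_{C^s}\le Cn^{qs}$. Take a real $u$ from Lemma 4.1 and set
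$$w(a)=u(\alpha_az)-u(\alpha_ay).$$
For $|a|\le4n$ the point $\alpha_ay$ misses the support of $\phi$, so
$$\nabla^2w(a)=\phi(\alpha_az)-\phi(\alpha_ay)=\phi(\alpha_az)\ge0.$$

We check the conditions of Lemma 4.3 for large $n$. Conditions 1 and 3 follow from $\|u\|_{C^1}\le Cn^{qs}$. Condition 2 holds because $z\in Z$ and $(4n)^{-k-1}\ge n^{-q}$. Condition 4 holds because $\phi(\alpha_az)=1$ for $|a|<n^{-q}/(2\Lambda)$. This contradicts Lemma 4.3. ∎

### Counting orbits

Let $f=\alpha_e$ and $\operatorname{dist}_n(x,y)=\max_{0\le j<n}\operatorname{dist}(f^jx,f^jy)$. Pesin's entropy formula [BP] gives $h:=h_\mu(f)\ge\lambda(e)>0$.

The Brin–Katok local entropy of $f$ has integral $h$ [BK]. It is invariant under the whole action, so it equals $h$ almost everywhere. Hence there are $\gamma>0$ and a set of measure greater than $3/4$ such that, for large $n$, the $\operatorname{dist}_n$-balls of radius $\gamma$ centered in this set have measure at most $\exp(-hn/2)$.

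Call a set *$n$-small* if its $\operatorname{dist}_n$-diameter is less than $\gamma$. For large $n$ it follows that
$$\text{a cover of a set of measure at least }\tfrac12\text{ needs at least }\tfrac14\exp(hn/2)\ \text{$n$-small sets.}\tag{4.2}$$

Choose $q\ge k+2$ and $\eta>0$ with
$$2\Lambda k/q+2\eta d\Lambda<h/2,$$
and take $Z$ from Lemma 4.4. Put
$$m=\Big\lfloor\frac{q\log n}{2\Lambda}\Big\rfloor,\qquad I=m\mathbb Z\cap[0,n),\qquad\ell=|I|=\lceil n/m\rceil.$$
Let $E_n$ be the set of $x$ such that $f^jx\notin Z$ for at most $2\eta\ell$ indices $j\in I$. By Markov's inequality, $\mu(E_n)\ge1/2$.

Partition $M$ into at most $C\exp(4d\sqrt n)$ cells whose images under $f^{-n}$ and $f^{2n}$ have diameter at most $\exp(-2\sqrt n)$. Fix a cell and a point $y$ in it.

Let $x$ lie in the same cell, and let $j\in I$ satisfy $f^jx\in Z$. Apply Lemma 4.4 to $f^jx$ and $f^jy$, with $t_+=2n-j$ and $t_-=n+j$. It shows that $f^jx$ lies in the $n^{-q}$-neighborhood of $\{\alpha_ay:|a|\le5n\}$.

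This neighborhood is covered by $Cn^k$ sets that are $m$-small. To see this, cover the ball $|a|\le5n$ by cubes of diameter $\gamma/(2\Lambda)$, and use
$$\operatorname{dist}_m(\alpha_ay,\alpha_{a'}y)\le\Lambda|a-a'|,\qquad \exp(\Lambda m)\,n^{-q}\le n^{-q/2}.$$
For the indices with $f^jx\notin Z$, use a cover of all of $M$ by $C\exp(d\Lambda m)$ sets that are $m$-small.

Now specify the cell, the set of exceptional indices, and one $m$-small set for each $j\in I$. Each such choice determines an $n$-small set. So $E_n$ is covered by at most
$$C\exp(4d\sqrt n)\cdot2^\ell\,(Cn^k)^\ell\,\big(C\exp(d\Lambda m)\big)^{2\eta\ell}$$
sets that are $n$-small. The exponential growth rate of this number is $2\Lambda k/q+2\eta d\Lambda<h/2$, which contradicts (4.2). **Hence $K=\mathbb R^k$.**

### Uniformity

Put $F_a(x)=\log\|D_x\alpha_a\|$. Given a unit vector $v$ and $\varepsilon>0$, choose $T>0$ with $\int F_{Tv}\,d\mu<\varepsilon T$. By unique ergodicity there is $\rho$ such that, for every $x$, the average of $F_{Tv}(\alpha_bx)$ over $|b|\le\rho$ is less than $\varepsilon T$. The chain rule gives
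$$F_{nTv}(x)\le2\Lambda|b|+\sum_{j=0}^{n-1}F_{Tv}(\alpha_b\alpha_{jTv}x).$$
Averaging over $|b|\le\rho$ yields $\sup F_{nTv}\le2\Lambda\rho+n\varepsilon T$.

Apply this to the coordinate vectors and their negatives. Subadditivity then gives $\sup F_a=o(|a|)$. Finally, apply the inequality $h_{\rm top}(g)\le d\log^+\operatorname{Lip}(g)$ to the powers of $\alpha_a$. It gives $h_{\rm top}(\alpha_a)=0$. ∎
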